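# The Tracy–Widom law for random subsets of tight frames and random submatrices of the Fourier matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choose a fixed proportion of the vectors of a deterministic incoherent tight frame at random. We prove that the extreme eigenvalues of their Gram matrix converge to the edges of the MANOVA law, as conjectured by Haikin, Zamir and Gavish. Under spectral gap conditions we prove that the fluctuations are Tracy–Widom. This applies to all real equiangular tight frames, to the Paley frames, and to random submatrices of the discrete Fourier and Walsh–Hadamard matrices.

## 1. Introduction

Let $P$ be a deterministic orthogonal projection on $\mathbb C^N$ of rank $\alpha N$. Let $I\subset\{1,\dots,N\}$ be uniformly random of size $\beta N$. The ratios $\alpha,\beta$ depend on $N$ and have limits in $(0,1)$. Up to scaling, the principal submatrix $P_I$ is the Gram matrix of a random subset of a tight frame.

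Dimension counting forces $(\alpha+\beta-1)_+N$ eigenvalues of $P_I$ to equal $1$ and $(\beta-\alpha)_+N$ to equal $0$. Let $\lambda_+$ and $\lambda_-$ be the largest and smallest of the remaining, *unforced*, eigenvalues. Put
$$\sigma=\sqrt{\alpha(1-\alpha)\beta(1-\beta)},\qquad r_\pm=\alpha(1-\beta)+\beta(1-\alpha)\pm2\sigma .$$

### Previous results

Haikin, Zamir and Gavish [HZG] conjectured that, for equiangular and similar frames, $P_I$ behaves like the Jacobi ensemble. In particular they conjectured that $\lambda_\pm-r_\pm\to0$ (their hypotheses H1 and H2).

Convergence of the empirical spectral distribution is known. It was proved by Farrell [F] for random Fourier submatrices, by Magsino, Mixon and Parshall [MMP] for conference matrices, and by Kunisky [K] for all incoherent tight frames.

For the extreme eigenvalues, the general norm bounds lose logarithmic factors [T]. Limits and Tracy–Widom laws are known when $P$ is Haar distributed [Co, J]. The recent universality theorem [CL] treats independent sample vectors in the Marchenko–Pastur class, and does not apply here.

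Kunisky [K, §1.4, Problems 2, 4 and 5] asks for the limit of $\lambda_+$, for a fluctuation theorem in any such model other than the Jacobi ensemble, and for the limit of $\lambda_-$. To my knowledge these questions have remained open. We answer all three.

### New results

Write $\circ$ for the entrywise product, and set
$$S=\frac{P-\alpha}{\sqrt{\alpha(1-\alpha)}},\quad T=S\circ\bar S,\quad \tilde T=S\circ S,\quad a=\frac{1-2\alpha}{\sqrt{\alpha(1-\alpha)}},\quad b=\frac{1-2\beta}{\sqrt{\beta(1-\beta)}}.$$
Both $T$ and $\tilde T$ are Hermitian. With $c>0$ fixed, consider the following conditions.

- **(F)** $\max_{i,j}|S_{ij}|\le N^{-1/2+o(1)}$.
- **(M)** $f^*Tf\le(1-c)\|f\|^2$ for all $f$ orthogonal to $\mathbf 1=(1,\dots,1)$.
- **(C)** $f^*\tilde Tf\le(1-c)\|f\|^2$ for all $f$.

"With overwhelming probability" means with probability $1-O(N^{-A})$ for every $A$.

**Theorem 1.** Under (F), $\lambda_\pm-r_\pm\to0$ in probability. With overwhelming probability,
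$$r_--N^{-1/17}\le\lambda_-\le\lambda_+\le r_++N^{-1/17}.$$
Under (F) and (M), $N^{-1/17}$ can be replaced by $N^{-2/3+\epsilon}$ for any $\epsilon>0$.

**Theorem 2.** Assume (F) and (M). Fix a sign with $\lim(a\pm b)\ne0$, which means that the edge $r_\pm$ stays away from $0$ and $1$. Then
$$\pm\frac{N^{2/3}(\lambda_\pm-r_\pm)}{\sigma|a\pm b|^{4/3}}$$
converges in law to $\mathrm{TW}_1$ if $P$ is real, and to $\mathrm{TW}_2$ if (C) holds. Any fixed number of extreme unforced eigenvalues converge jointly to the top points of the corresponding Airy point process.

**Corollary.**

1. Theorem 1, with exponent $-2/3+\epsilon$, holds for all equiangular tight frames. Theorem 2 holds for all real ones, and for those built from skew conference matrices, such as the complex Paley frames.
2. Let $U$ be unitary with entries at most $N^{-1/2+o(1)}$ in modulus. Choose $\alpha N$ rows and, independently, $\beta N$ columns uniformly at random. The extreme unforced squared singular values of the submatrix satisfy $\lambda_\pm-r_\pm\to0$ in probability.
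3. If $U$ is the Fourier matrix of a finite abelian group, they also satisfy Theorem 2. The limit is $\mathrm{TW}_1$ for $(\mathbb Z/2)^n$ and $\mathrm{TW}_2$ for all other groups, including $\mathbb Z/N$.

*Proof.* In (1), $S_{ii}=0$ and $T=(\mathbf 1\mathbf 1^*-1)/(N-1)$. In the skew case $S$ is purely imaginary, so $\tilde T=-T$.

In (2), condition on the rows. Then $S_{ij}=\sum_k\eta_k\bar U_{ki}U_{kj}$, where $\eta$ is the indicator of the row set, normalised to mean $0$ and variance $1$. Hoeffding's inequality for sampling without replacement gives (F) with probability tending to one.

In (3), $T$ and $\tilde T$ are convolution operators. Their eigenvalues are $N^{-1}\sum_k\eta_k\eta_{k+h}$ and $N^{-1}\sum_k\eta_k\eta_{h-k}$. By the bounded differences inequality for permutations, these are uniformly within $o(1)$ of $1_{h=0}$ and $N^{-1}\#\{k:2k=h\}$ respectively. The last number is at most $1/2$ unless the group is $(\mathbb Z/2)^n$, in which case $P$ is real. ∎

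### Method

Péché [P] proved edge universality for sample covariance matrices of every aspect ratio. Her idea was to weight the odd and even steps of long paths separately, and then to show that only paths whose edges are read exactly twice matter.

Our argument, in generating function form, has a resemblance to this idea. The substitution
$$\lambda=\alpha(1-\beta)+\beta(1-\alpha)+\sigma w+\sigma w^{-1}$$
can be read as assigning a weight to each of her four double steps: up-down, down-up, up-up and down-down. It turns the resolvent into a sum over alternating words (compare [FS, K]).

In our model the edge weights $S_{ij}$ are deterministic, so an edge read only once does not vanish in expectation. The main new point, Lemma 5, is that the bound $\|S\|=O(1)$ still forces edges to pair up.

We also use Stein's method for concentration [Ch] and the self-improving estimates customary in proofs of local laws. The tightness argument follows an idea of [BMP]. Apart from classical facts, we quote two results.

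**Theorem A** [K, Theorem 1.9]. Assume (F), and let $Q$ be diagonal with independent Bernoulli$(\lim\beta)$ entries. The empirical spectral distribution of $QPQ$ converges in probability to the MANOVA law, which has a positive density on $(\lim r_-,\lim r_+)$.

**Theorem B** (Bourgade and Huang; a special case of [BH, Theorem 1.12]). Let $\vartheta\in\{1,2\}$. Let $s(y)=c_N+\sum_i(x_i-y)^{-1}$, with $c_N\in\mathbb R$ deterministic and at most $N$ random real points $x_i$. Put $F=\prod_{j=1}^ps(y_j)$, $F_j=\prod_{k\ne j}s(y_k)$, and
$$\mathcal L_N=\mathbb E\Big[\big(s(y)^2-y+(\vartheta-1)s'(y)\big)F+\vartheta\sum_{j=1}^pF_j\,\partial_{y_j}\frac{s(y)-s(y_j)}{y-y_j}\Big].$$
Suppose that for every $p\ge0$, $\mathcal L_N\to0$ uniformly for $y,y_j$ in compact subsets of $\mathbb C\setminus\mathbb R$. Then $\sum_i\delta_{x_i}$ converges in law, in the vague topology, to the $\mathrm{Airy}_{2/\vartheta}$ process.

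Theorem B is used only for Theorem 2. Replacing $P$ by $1-P$ exchanges the two edges, so we treat only $\lambda_+$. Condition (F) is assumed throughout.

## 2. Algebra

Write $\langle A\rangle=N^{-1}\operatorname{tr}A$ and $\|A\|_{\max}=\max|A_{ij}|$. Let $[g]$ be the diagonal matrix with diagonal $g$. Let $Q$ be the coordinate projection onto $I$, and put
$$D=[d]=\frac{Q-\beta}{\sqrt{\beta(1-\beta)}} .$$
Then $S^2=1+aS$, $D^2=1+bD$ and $\operatorname{tr}S=\operatorname{tr}D=0$. Define
$$R=R(w)=(S^{-1}-wD)^{-1}=S+wSDS+w^2SDSDS+\cdots,\qquad z=w+w^{-1}.$$

We have $R-S=wSDR=wRDS$, and hence $RS=1+aR+wRD$. Let $R'=R(w')$. Substituting into $\langle R\rangle=w\langle DRS\rangle$ and $R'R=R'S(1+wDR)$ gives
$$(1-w^2)\langle R\rangle=w(a+bw)\langle DR\rangle,\tag{1}$$
$$(1-ww')R'R=1+aR'+w'R'D+wDR+w(a+bw')R'DR.\tag{2}$$
Also $R-R'=(w-w')R'DR$.

By the classical decomposition of two projections, $\mathbb C^N$ is an orthogonal sum of subspaces of dimension one or two, invariant under $P$ and $Q$. Pair one-dimensional blocks of types $(P,Q)=(1,1)$ and $(0,0)$ as far as possible, and likewise those of types $(0,1)$ and $(1,0)$. Each unforced eigenvalue $\lambda$ then has a block
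$$Q=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad P=\begin{pmatrix}\lambda&\sqrt{\lambda(1-\lambda)}\\ \sqrt{\lambda(1-\lambda)}&1-\lambda\end{pmatrix}.$$
On it, $SD$ has determinant $1$ and trace $\mu=2+(\lambda-r_+)/\sigma$. Therefore, on this block,
$$\det(S^{-1}-wD)=-w(z-\mu),\qquad R=\frac{S+w(b-D)}{w(z-\mu)}.\tag{3}$$

Now count one such block for each of the $\beta N$ eigenvalues of $P_I$, forced or not. This leaves the signed numbers $(1-\alpha-\beta)N$ and $(\alpha-\beta)N$ of blocks of types $(0,0)$ and $(1,0)$. Adding the traces gives, with $t=\sqrt{(1-\beta)/\beta}$,
$$\langle R\rangle=\frac{a+bw}{w}\Big(\frac1N\sum_{i=1}^{\beta N}\frac1{z-\mu_i}-G(w)\Big),\qquad G(w)=\frac{(1-\beta)w}{t^2+atw-w^2}.\tag{4}$$
Since $t^2-1=bt$, we have $G'(1)=(a+b)^{-2}$ when $a+b\neq0$.

The row sums of $T$ are $1+aS_{ii}$. So, if $1-|\omega|\ge N^{-2/5}$,
$$\|(1-\omega T)^{-1}\|\le\frac2{1-|\omega|}.\tag{5}$$
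If moreover (M) holds, and $\omega\ge0$ or $\omega=1+o(1)$, then
$$\|(1-\omega T)^{-1}f\|\le C\|f\|\qquad(f\perp\mathbf 1).\tag{6}$$
Indeed, let $\Pi$ project onto $\mathbf 1^\perp$. The bound (6) is clear for $T_0=1-\Pi+\Pi T\Pi$. It transfers to $T$ by the resolvent identity and (5), because $\|T-T_0\|\le N^{-1/2+o(1)}$.

## 3. Calculus for a random subset

For a function $F$ of $d$, let $F^{mn}$ be its value after swapping $d_m$ and $d_n$. Put $\nabla_{mn}F=(F^{mn}-F)/(d_n-d_m)$ if $d_m\ne d_n$, and $0$ otherwise. Let $\mathbb A_m$ be the average over those $n$ with $d_n\ne d_m$. Explicitly,
$$\mathbb A_mF_n=\frac1N\sum_n\Big(1-\frac{d_n}{d_m}\Big)F_n=\frac1N\sum_n(1+bd_n-d_md_n)F_n.\tag{7}$$
Set $\nabla_m=\mathbb A_m\nabla_{mn}$. Swapping $m$ with a uniform index of the opposite type exchanges the laws conditioned on $m\in I$ and on $m\notin I$. Hence
$$\mathbb E[d_mF]=\sqrt{\beta(1-\beta)}\,\big(\mathbb E[F\mid m\in I]-\mathbb E[F\mid m\notin I]\big)=\mathbb E\nabla_mF.\tag{8}$$

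Fix $\Psi\in[N^{-1/2},N^{-1/3}]$ and put $\delta=(N\Psi^3)^{1/2}$. We often use
$$\sqrt N\Psi^2\le\delta^2\le1,\qquad\sqrt N\Psi^3=\delta^2N^{-1/2}.$$
The lemmas of this section hold in each of two settings.

**Local setting.** There is one parameter $w\in[0,1)$, so $R$ is Hermitian. Let $\Lambda$ be the $\ell^q$ norm of the entries of $R$, with $q=2\lceil\log N\rceil$. Put $\Lambda=\infty$ if $R$ is undefined. Thus $\|R\|_{\max}\le\Lambda\le e\|R\|_{\max}$. We write $X\prec Y$, or $X=O_\prec(Y)$, if for all $C,\tau,A>0$ and large $N$,
$$\mathbb P\big(\Lambda\le C\Psi,\ |X|>N^\tau Y\big)\le N^{-A}.$$

**Global setting.** The symbol $\prec$ is defined without the event $\Lambda\le C\Psi$. There are finitely many parameters $|w|<1$. Each satisfies $\|R(w)\|\le N^{C}$ surely and $\|R(w)\|_{\max}\prec\Psi$.

All estimates are uniform in indices and in deterministic vectors, so polynomially many can be used at once. The Woodbury formula gives
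$$\nabla_{mn}R=\sum_{i,k\in\{m,n\}}c_{ik}\,Re_ie_k^TR,\qquad \begin{pmatrix}c_{mm}&c_{mn}\\c_{nm}&c_{nn}\end{pmatrix}=\begin{pmatrix}w&0\\0&-w\end{pmatrix}+O(\|R\|_{\max}).\tag{9}$$
In particular, on $\{\Lambda\le C\Psi\}$ a swap changes $\Lambda$ by $O(\Psi^2)$. Swaps preserve the law of $d$. So any deterministic $\prec$ bound for $F$ also holds for every $F^{mn}$.

**Lemma 3.** Let $X=\sum_md_mu_m-Y$, where $u_m$ and $Y$ are scalars or $N\times N$ matrices. Assume they are polynomially bounded in $N$ (in the local setting, on each event $\Lambda\le C\Psi$). Put $U_{mn}=\|u_m\|+\|u_m^{mn}\|$ and
$$\mathcal E_1=\Big\|\sum_m\nabla_mu_m-Y\Big\|,\quad\mathcal E_2=\frac\Psi N\sum_{m,n}U_{mn},\quad\mathcal E_3=\frac1N\sum_{m,n}U_{mn}\|\nabla_{mn}X\|.$$
If $\mathcal E_1,\mathcal E_2\prec\varepsilon$ and $\mathcal E_3\prec\varepsilon^2$ for a deterministic $\varepsilon\ge N^{-C}$, then $\|X\|\prec\varepsilon$.

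*Proof.* In the global setting put $\chi=1$. In the local setting put $\chi=\theta(\Lambda/\Psi)$, where $\theta$ is smooth, equals $1$ on $[0,C]$ and vanishes beyond $2C$. Then $\nabla_{mn}\chi=O(\Psi)$, and both $\chi$ and $\chi^{mn}$ vanish unless $\Lambda\le3C\Psi$. A tilde on $X,u,Y$ denotes multiplication by $\chi$.

Let $\Phi(X)=(X^*X)^{p-1}X^*$. By (8) and the product rule,
$$\mathbb E\langle\tilde X\Phi(\tilde X)\rangle=\mathbb E\Big\langle\Big(\sum_m\nabla_m\tilde u_m-\tilde Y\Big)\Phi(\tilde X)\Big\rangle+\mathbb E\sum_m\mathbb A_m\big\langle\tilde u_m^{mn}\,\nabla_{mn}\Phi(\tilde X)\big\rangle.\tag{10}$$
For scalars, omit the trace.

Suppose $\|X\|\prec\Xi$ with $\Xi\ge\varepsilon$. The cutoff adds $O(\mathcal E_2)$ to $\mathcal E_1$ and $O_\prec(\Xi\mathcal E_2)$ to $\mathcal E_3$. Let $|\cdot|_{2p}$ be the normalised Schatten norm. Each of the last traces in (10) is at most
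$$C_p\|\tilde u_m^{mn}\|\,\|\nabla_{mn}\tilde X\|\,\big(|\tilde X|_{2p}^{2p-2}+|\tilde X^{mn}|_{2p}^{2p-2}\big).$$
Apply swap invariance to the second summand. For $M^{2p}=\mathbb E|\tilde X|_{2p}^{2p}$ we obtain
$$M^{2p}\le N^\tau\big(\varepsilon M^{2p-1}+\varepsilon\Xi M^{2p-2}\big)+N^{-A}.$$
Since $\|\cdot\|\le N^{1/2p}|\cdot|_{2p}$ and $p$ is arbitrary, $\|X\|\prec\sqrt{\varepsilon\Xi}$. Iterate, starting from a polynomial $\Xi$. ∎

**Lemma 4.** For deterministic $A$ with $\|A\|\le C$, we have $\|A\circ(R-S)\|\prec\sqrt N\Psi^2$.

*Proof.* Take $u_m=wA\circ(Se_me_m^TR)$ and $Y=0$ in Lemma 3. Use (9) and $\|A\circ xy^T\|\le\|x\|_\infty\|y\|_\infty\|A\|$. They give
$$\|u_m\|\prec N^{-1/2}\Psi,\qquad\|\nabla_{mn}u_m\|\prec N^{-1/2}\Psi^2,\qquad\|\nabla_{mn}X\|\prec\Psi^2.$$
So $\mathcal E_1,\mathcal E_2\prec\sqrt N\Psi^2$ and $\mathcal E_3\prec\sqrt N\Psi^3\le N\Psi^4$. ∎

A *leg* is a random vector $\xi=Bx-y$ with $\|\xi\|_\infty\prec\Psi$. Here $x,y$ are deterministic of norm $O(1)$, and $B$ is $R(w')$ or $R(w')^T$. Put $\hat\xi=Bx$. The *kernel* of the leg is $\tilde T$ if $B=R(w')$, and $T$ if $B=R(w')^T$. By Lemma 4, $S\circ B$ differs from the kernel by $O_\prec(\sqrt N\Psi^2)$ in operator norm.

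**Lemma 5 (edges pair up).** Let $r\ge0$ be fixed. Let $\xi^1,\dots,\xi^r$ be legs with parameters $w_s$ and kernels $T^s$. Let $v$ be deterministic with $\|v\|\le C$. Put $\psi_l=v_l\prod_s\xi^s_l$, and let $\psi^s_l$ be the same product without $\xi^s_l$. Then
$$\sum_l\psi_l(R-S)_{lj}=\sum_sww_s\sum_{l,m}\psi_l^s\,T^s_{lm}\,\hat\xi^s_mR_{mj}+O_\prec(\delta\Psi^r).$$

*Proof.* The left side is $\sum_md_mu_m$, where $u_m=w\phi_mR_{mj}$ and $\phi=S^T\psi$. Note that $\|\phi\|\prec\Psi^r$. Let $Y$ be the main term on the right.

Put $h_m=\Psi+\sum_s|y_m^s|$. Then $\hat\xi^s_m\prec h_m$, $\|h\|\le C\sqrt N\Psi$ and $\|h\|_4\le C$. By (9), the product rule and $\sum_l|v_lS_{lm}|\le C$,
$$\nabla_{mn}\phi_m=\sum_sw_sp^s_m\hat\xi^s_m-q^n_m+O_\prec\big(\Psi^r(h_m^2+h_n^2)\big),\tag{11}$$
where
$$p^s=(S\circ B^s)^T\psi^s,\qquad q^n=S^T\sum_sw_s\hat\xi_n^s\,(\psi^s\circ B^se_n).$$
We have $\|q^n\|\prec\Psi^rh_n$ and $\|p^s\|_\infty\prec\Psi^r$. By Lemma 4,
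$$\|p^s-(T^s)^T\psi^s\|\prec\sqrt N\Psi^{r+1}.$$
Thus $\|p^s\|\prec\Psi^{r-1}$, and writing $\hat\xi^s=\xi^s+y^s$ gives $\|p^s\circ\hat\xi^s\|\prec\Psi^r$. It follows from (11) that
$$\frac1N\sum_{m,n}|\phi_m^{mn}|^2\prec\Psi^{2r},\qquad\frac1N\sum_{m,n}U_{mn}^2\prec\Psi^{2r+2}.\tag{12}$$

Now expand $\nabla_{mn}u_m=w(\nabla_{mn}\phi_m)R_{mj}+w\phi_m^{mn}\nabla_{mn}R_{mj}$, and apply $\sum_m\mathbb A_m$.

- The first term of (11) gives $Y+O_\prec(N\Psi^{r+3})$.
- The remainder in (11) gives $O_\prec(N\Psi^{r+3})$.
- The terms with $q^n$ and with $\nabla_{mn}R_{mj}$ give $O_\prec(\sqrt N\Psi^{r+2})$, by Cauchy–Schwarz.

Together with (12), this shows $\mathcal E_1,\mathcal E_2\prec\delta^2\Psi^r$.

Finally, a swap changes each entry of a leg or of $R$ by $O_\prec(\Psi(h_m+h_n))$. Since $\|v\|_1\le C\sqrt N$ and $T^s_{lk}\prec N^{-1}$, we get $\nabla_{mn}X\prec\sqrt N\Psi^{r+1}(h_m+h_n)$. By (12), $\mathcal E_3\prec N\Psi^{2r+3}=\delta^2\Psi^{2r}$. Lemma 3 applies. ∎

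## 4. No outliers

**Proposition 6.** Fix $\epsilon>0$. Let $K\ge1$ and $L\ge N^\epsilon$ satisfy $L^{30}K^3\le N$. Assume either (M) or $L\ge K$. With overwhelming probability, $R(w)$ exists for all $w\in[0,1-1/K]$ and
$$\|R(w)\|_{\max}\le L^3\sqrt{K/N}.$$

*Proof.* Fix $w$ and work in the local setting with $\Psi=L^3\sqrt{K/N}$. Then $\delta\le L^{-3}$. By (5) or (6), every $f\perp\mathbf 1$ equals $(1-w^2T)g$ for some $g$ with $\|g\|\le CL\|f\|$.

Suppose that for all deterministic unit vectors $x$ and all $j$,
$$x^*(R-S)e_j\prec\rho\Psi,\qquad\|Re_j\|\prec\sqrt N\,\Theta,\tag{13}$$
where $1\le\rho\le1/\Psi$ and $N^{-1/2}\le\Theta\le\Psi$. By Lemma 5 with $r=0$, this holds for $\rho=1/\Psi$ and $\Theta=\Psi$. Put $\kappa=1+\delta^2\rho$. We show that (13) improves itself.

**Step 1.** *For a deterministic unit vector $g$ and $f=(1-w^2T)g$,*
$$\|R[f]R\|_{\max}\prec\kappa N^{-1/2},\qquad\operatorname{tr}([f]R)\prec\kappa.\tag{14}$$

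The columns of $[g]S$ and the rows of $S[g]S$ have norm $\prec N^{-1/2}$. By (13),
$$(R[g]S)_{im}=(S[g]S)_{im}+O_\prec(\rho\Psi N^{-1/2}).$$
So this entry is dominated by $\gamma_{im}=|(S[g]S)_{im}|+\rho\Psi N^{-1/2}$. We have $\gamma_{im}\prec N^{-1/2}$ and $\sum_m\gamma_{im}\prec\rho\sqrt N\Psi$. Since $(S[g]S)_{mm}=(Tg)_m$, formula (9) gives
$$\nabla_{mn}(R[g]S)_{im}=wR_{im}(Tg)_m+O_\prec(\rho\Psi^2N^{-1/2}+\Psi\gamma_{nm}).\tag{15}$$

In Lemma 3 take $u_m=w(R[g]S)_{im}R_{mj}$ and $Y=w^2(R[Tg]R)_{ij}$. Then $X=(R[f]R)_{ij}-(R[g]S)_{ij}$. By (15),
$$\mathcal E_1,\mathcal E_2\prec\rho\sqrt N\Psi^3\le\kappa N^{-1/2}.$$
Suppose $\|R[f]R\|_{\max}\prec\Xi$ with $\Xi\ge\kappa N^{-1/2}$. Then (9) gives $\nabla_{mn}X\prec\Psi\Xi$, so $\mathcal E_3\prec\kappa N^{-1/2}\Xi$. Hence $\Xi$ can be replaced by $(\kappa N^{-1/2}\Xi)^{1/2}$. Iteration proves the first bound.

Next take $u_m=w((R-S)[g]S)_{mm}$ and $Y=w^2\operatorname{tr}([Tg]R)$. Then
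$$X=\operatorname{tr}([f]R)-\operatorname{tr}([g]S)-w\sum_md_m(Tg)_m.$$
The last two terms are $\prec1$, by (F) and Hoeffding's inequality. By (15), $\mathcal E_1,\mathcal E_2\prec\rho\sqrt N\Psi^2\le\kappa$. The first bound gives $\nabla_{mn}X\prec\kappa N^{-1/2}$, so $\mathcal E_3\prec\rho\Psi\kappa\le\kappa$. This proves (14).

**Step 2.** *We have $\langle R\rangle\prec\delta\Psi$. Also $x^*(R-S)x'\prec\rho$ for deterministic unit vectors $x,x'$.*

By (1), $\langle R\rangle=\sum_md_mu_m$, where $u_m$ is a deterministic $O(K/N)$ multiple of $R_{mm}$. Since $\nabla_{mn}\langle R\rangle\prec\Psi^2$, we get $\mathcal E_1,\mathcal E_2\prec K\Psi^2$ and $\mathcal E_3\prec K\Psi^3$. The first claim follows from $K\le N\Psi^2$.

For the second, put $v=Sx$, $u_m=w\bar v_m(Rx')_m$ and $h_m=\rho\Psi+|v_m|+|(Sx')_m|$. Then
$$u_m\prec|v_m|h_m,\qquad\nabla_{mn}u_m\prec|v_m|\Psi(h_m+h_n),\qquad\nabla_{mn}X\prec h_m^2+h_n^2.$$
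So $\mathcal E_1,\mathcal E_2\prec\rho\sqrt N\Psi^2\le\rho$, and $\mathcal E_3\prec\|h\|_6^3\prec1+\sqrt N\rho^3\Psi^3\prec\rho^2$.

**Step 3.** *For deterministic $v$ with $\|v\|\le C$,*
$$V:=\sum_l\bar v_lR_{ll}R_{lj}\prec L\kappa(\Theta+\delta\Psi).\tag{16}$$

Let $g^m_l=\bar v_lS_{lm}$ and $\phi_m=\operatorname{tr}([g^m]R)$. As $\|S\|\le C$, we have $\|\phi\|\prec\Psi$. The vector $g^m$ is $N^{-1}(v^*S)_m\mathbf 1$ plus a vector orthogonal to $\mathbf 1$ of norm $\prec N^{-1/2}$. Steps 1 and 2 and (9) therefore give
$$\phi_j\prec\delta\Psi+L\kappa N^{-1/2},\qquad\nabla_{mn}\phi_m\prec\|R[g^m]R\|_{\max}\prec|(v^*S)_m|\Psi^2+L\kappa/N.$$
Now apply Lemma 3 to
$$X=V-\phi_j=\sum_l\bar v_lR_{ll}(R-S)_{lj}=\sum_md_m\,w\phi_mR_{mj}.$$
Directly, $\nabla_{mn}X\prec\sqrt N\Psi^3$. Cauchy–Schwarz gives $\mathcal E_1\prec L\kappa\Theta$ and $N^{-1}\sum U_{mn}\prec L\kappa\sqrt N\Psi^2$. So $\mathcal E_2\prec L\kappa\Theta$ and $\mathcal E_3\prec L\kappa\delta^2\Psi^2$. This proves (16).

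**Step 4: two estimates for the main variable.** Fix a deterministic unit vector $x$. From now on
$$v=Sx,\qquad u_m=w\bar v_mR_{mj},\qquad X=x^*(R-S)e_j=\sum_md_mu_m.$$
Since $wv^*DR=x^*(R-S)$, (13) implies
$$w\sum_m\bar v_m(1+bd_n-d_md_n)R_{mk}\prec|(v^*S)_k|+\rho\Psi\prec1.\tag{17}$$

Insert (9) into $\sum_m\nabla_mu_m$. The leading $mm$ term is $w^2V$. The leading $nn$ term is $\prec N^{-1}\sum_n|R_{nj}|\prec\Theta$, by (7) and (17). The rest is $\prec\sqrt N\Psi^3$. Thus
$$\sum_m\nabla_mu_m\prec L\kappa(\Theta+\delta\Psi).\tag{18}$$

Next let $x'$ be a deterministic unit vector, and let $X'$ be $x'^*Re_k$ or its conjugate. Write $(x'^*R)_m=y_m+\rho'\xi_m$, with $\xi$ a leg. In general we take $y_m=(x'^*S)_m$ and $\rho'=\rho$. If $x'$ is a coordinate vector, we may take $y=0$ and $\rho'=1$. Put $h_m=|y_m|+\rho'\Psi$. We claim that
$$\sum_m\mathbb A_m\,u_m^{mn}\nabla_{mn}X'\prec\|y\|\Psi^2+\rho'\Psi(\Theta+\delta\Psi).\tag{19}$$

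Up to conjugation,
$$\nabla_{mn}X'=w(x'^*R)_mR_{mk}-w(x'^*R)_nR_{nk}+O_\prec(\Psi^2(h_m+h_n)).$$
Dropping the remainder and replacing $u_m^{mn}$ by $u_m$ costs $O_\prec(\rho'\sqrt N\Psi^4)$. By (7) and (17), the second term contributes $\prec N^{-1}\sum_nh_n|R_{nk}|\prec\rho'\Psi\Theta$. In the first term, $y$ contributes $\prec\|y\|\Psi^2$.

It remains to bound $\rho'\sum_l\bar v_l\xi^1_l\xi^2_lR_{lj}$, where the legs $\xi^1,\xi^2$ are $\xi,Re_k$ or their conjugates. Split $R=S+(R-S)$. The part with $S_{lj}$ is $\prec\rho'\Psi\Theta$, by Cauchy–Schwarz. Apply Lemma 5 to the other part.

The deterministic vector $(\bar v_lT^s_{lm})_l$ has norm $\prec N^{-1}$. By (13) and Step 2, its scalar product with either leg is $\prec N^{-1}$. Each main term in Lemma 5 is therefore $\prec N^{-1}\|\hat\xi^s\|\,\|Re_j\|\prec\Psi\Theta$. The error in that lemma is $O_\prec(\delta\Psi^2)$. This proves (19).

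**Step 5: moments of $X$.** We return to (10), with $Y=0$, and keep the cancellations in its last term.

As a function of the entries of $R$, the cutoff $\chi$ has gradient of $\ell^1$ norm $O(1/\Psi)$. Its Hessian is $O(q/\Psi^2)$ as a bilinear form on $\ell^\infty$. So
$$\nabla_{mn}\chi=\operatorname{Re}\sum_{i,k}\chi_{ik}\nabla_{mn}R_{ik}+O_\prec(\Psi^2),\qquad\sum_{i,k}|\chi_{ik}|\le C/\Psi,$$
where the $\chi_{ik}$ do not depend on $m,n$. The coordinate case of (19) gives
$$\sum_m\mathbb A_m\,u_m^{mn}\nabla_{mn}\chi\prec\Theta+\delta\Psi.\tag{20}$$

Take $x'=x$ and $k=j$ in Step 4, so that $X\prec\rho'\Psi$. We have
$$\nabla_{mn}\tilde X=\chi\nabla_{mn}X+X\nabla_{mn}\chi+O_\prec(\Psi^2(h_m+h_n))\prec\Psi(h_m+h_n),$$
and $\tilde u_m^{mn}=\chi u_m^{mn}+O_\prec(|v_m|\Psi^2)$. Define
$$\varepsilon=(\sqrt\rho+L\kappa)\Psi\ \text{ for general }x,\qquad\varepsilon=L\kappa\big(\sqrt{\Theta\Psi}+\sqrt\delta\,\Psi\big)\ \text{ for }x=e_i.\tag{21}$$
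By (18), (19) and (20),
$$\sum_m\nabla_m\tilde u_m\prec\varepsilon,\qquad\sum_m\mathbb A_m\,\tilde u_m^{mn}\nabla_{mn}\tilde X\prec\varepsilon^2.$$
The second bound also holds with $\tilde X$ conjugated. Moreover $\nabla_{mn}\tilde X\prec\varepsilon$, and
$$\sum_m\mathbb A_m|\tilde u_m^{mn}|\,|\nabla_{mn}\tilde X|^2\prec\Psi^3\big(\|y\|^2+\rho'^2\sqrt N\Psi^2\big)\prec\varepsilon^3.$$
For general $x$, the last step uses $\rho^2\sqrt N\Psi^2=\rho^{3/2}\delta\sqrt{\rho\Psi}\le\rho^{3/2}$.

Expand $\nabla_{mn}\Phi(\tilde X)$ in (10) to first order, with a second-order remainder. This gives
$$M^{2p}\le N^\tau\sum_{i=1}^{2p}\varepsilon^iM^{2p-i}+N^{-A}.$$
Hence $X\prec\varepsilon$.

**Step 6: conclusion.** Since $L\delta^2\le L^{-5}$, the first case of (21) lets us replace $\rho$ by $\max(\sqrt\rho,L,L^{-5}\rho)$. After boundedly many repetitions, $\rho=L$ and $\kappa\le2$.

Apply (14), rescaled, to $f=\mathbf 1$. By (5), $\|g\|\le CK\sqrt N$. So $\|Re_j\|^2=(R^2)_{jj}\prec K$, and we may take $\Theta=L^{-3}\Psi$. The second case of (21) now gives $\Lambda\prec L^{-1/2}\Psi$. By the definition of the local $\prec$,
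$$\mathbb P\big(\Psi/2\le\Lambda(w)\le2\Psi\big)\le N^{-A}.$$

Take a union bound over a grid of mesh at most $N^{-3}$ in $[0,1-1/K]$. By (F), $\Lambda(0)<\Psi/2$. If $\Lambda<\Psi/2$ at a grid point, then $\|R\|\le N$ there. A Neumann series shows that $R$ exists, with $\Lambda\le\Psi$, up to the next grid point. At that point $\Lambda<\Psi/2$ again, because $[\Psi/2,2\Psi]$ is excluded. Induction finishes the proof. ∎

**Proof of Theorem 1.** By (3), if $R$ exists on $[0,1-1/K]$, then every unforced eigenvalue has $\mu\le2+O(K^{-2})$. In general take $K=L=N^{1/33}$. Under (M), take $L=N^\epsilon$ and $K=N^{1/3-10\epsilon}$ with $\epsilon$ arbitrarily small. This gives the upper bounds on $\lambda_+$.

The set $I$ can be coupled with a Bernoulli set so that they differ in $o(N)$ places with probability tending to one. This does not change the limiting spectral distribution. So Theorem A gives $\lambda_+\ge r_+-o(1)$ in probability. ∎

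## 5. The loop equations

Assume the hypotheses of Theorem 2. Let $\vartheta=2$ if $P$ is real and $\vartheta=1$ under (C). From now on put
$$\mathfrak a=a+b,\qquad K=(N/\mathfrak a^2)^{1/3},\qquad\Psi=N^{-1/3},$$
$$x_i=K^2(\mu_i-2),\qquad s(y)=\mathfrak a^2KG(1)+\sum_i\frac1{x_i-y}.$$
The $x_i$ are the eigenvalues rescaled as in Theorem 2. Fix any sequence $\ell=N^{o(1)}$ tending to infinity, and let
$$\mathcal Y=\{y:|y|\le\ell,\ |\operatorname{Im}y|\ge1/\ell\}.$$

**Proposition 7.** For each fixed $p$, $\mathcal L_N=O(N^{-1/61})$ uniformly for $y,y_1,\dots,y_p\in\mathcal Y$.

In this section $\prec$ has its global meaning. It absorbs powers of $\ell$. For $y\in\mathcal Y$, let $\zeta=\sqrt y$ with $\operatorname{Re}\zeta>0$. Let $w$ solve $w+1/w=2+y/K^2$ with $|w|<1$. Then $w=1-\zeta/K+O_\prec(K^{-2})$.

By a net argument, the bounds below hold simultaneously on $\mathcal Y$. After enlarging $\ell$, Cauchy's formula lets us take derivatives and divided differences of them in $y$.

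**Lemma 8.** For $y\in\mathcal Y$, $\|R\|_{\max}\prec\Psi$ and $\|RDR\|_{\max}\prec1$.

*Proof.* Fix $\gamma\in(0,1/30]$. Put $w_0=1-N^{\gamma-1/3}+iN^{-3}$ and $R_0=R(w_0)$. The small imaginary part makes $R_0$ polynomially bounded. Proposition 6, with $L$ an arbitrarily small power of $N$, and a Neumann series give
$$\|R_0\|_{\max}\prec N^{-\gamma/2}\Psi.$$

Compare $Re_j$ with $R_0e_j$ block by block. As $\mathfrak a$ stays away from $0$, $R$ is bounded on the one-dimensional blocks. It is also bounded on blocks where $|\mu-2|$ exceeds a small constant.

On the other blocks, $\lambda$ stays away from $0$ and $1$. So the numerator in (3) has off-diagonal entries bounded away from zero. The component of $e_j$ in a block is an eigenvector of $Q$, so this numerator preserves its norm up to constants. The ratio of the denominators is $\prec N^{2\gamma}$. Hence
$$\|Re_j\|\prec1+N^{2\gamma}\|R_0e_j\|.$$

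Put $\nu=\frac{w-w_0}{w(a+bw_0)}=O(N^\gamma\Psi)$. Identity (2) reads
$$R=-\nu+\nu(1-ww_0)R_0R+\big\{R_0-\nu(aR_0+w_0R_0D+wDR)\big\}.\tag{22}$$
Cauchy–Schwarz now gives $\|R\|_{\max}\prec N^{4\gamma}\Psi$, and $\gamma$ is arbitrarily small. The second claim follows from $RDR=\partial_wR$ and Cauchy's formula. ∎

We are now in the global setting, with $\delta=1$. Define the bilinear form
$$\mathcal C(A,B)=\frac1N\sum_lA_{ll}B_{ll}-\langle A\rangle\langle B\rangle-\frac1N\langle AB\rangle-\frac{\vartheta-1}N\langle AB^T\rangle.$$
When $\vartheta=2$, every $R(w)$ is a symmetric matrix.

**Lemma 9.** For $y,y'\in\mathcal Y$,
$$\mathcal C(R,R')\prec N^{-1/60}\Psi^2,\qquad\mathcal C(R,R'^2/N)\prec N^{-1/60}\Psi^3.$$

*Proof.* Take $\gamma=1/30$. Up to (24), we also allow the parameter $w_0$.

For a unit vector $g$, Lemma 5 with $r=1$ gives
$$\sum_l\big((1-ww'T)g\big)_lR'_{il}R_{lj}\prec\Psi,\qquad\sum_l\big((1-ww'\tilde T^T)g\big)_lR'_{li}R_{lj}\prec\Psi.$$
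Here and below, replacing $(R-S)_{lj}$ by $R_{lj}$ in Lemma 5 costs only $O_\prec(\Psi^r)$.

The rows of $T$ and $\tilde T$ have norm $\prec N^{-1/2}=\Psi^{3/2}$. Apply (6) to the part of a row of $T$ orthogonal to $\mathbf 1$. For $\tilde T$, use either (C) or, in the real case, $\tilde T=T$. This yields
$$\begin{aligned}\sum_mT_{lm}R'_{im}R_{mj}&=\tfrac1N(R'R)_{ij}+O_\prec(\Psi^{5/2}),\\ \sum_m\tilde T_{lm}R'_{mi}R_{mj}&=\tfrac{\vartheta-1}N(R'R)_{ij}+O_\prec(\Psi^{5/2}).\end{aligned}\tag{23}$$

Take four such matrices $R_1,\dots,R_4$. Apply Lemma 5 with $r=3$ and $v=N^{-1/2}\mathbf 1$, and then (23). Up to $O_\prec(\Psi^{9/2})$, the average $N^{-1}\sum_l(R_1)_{li}(R_2)_{il}(R_3)_{lk}(R_4)_{kl}$ equals
$$N^{-2}\big[(R_2R_1)_{ii}(R_4R_3)_{kk}+(R_2R_3)_{ik}(R_4R_1)_{ki}+(\vartheta-1)(R_2R_4)_{ik}(R_3R_1)_{ki}\big].$$
Averaging over $i$ and $k$ gives
$$\mathcal C(R_1R_2/N,\ R_3R_4/N)\prec\Psi^{9/2}.\tag{24}$$

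In (22), the term in braces has entries $\prec N^{-\gamma/2}\Psi$. Since $|\mathcal C(A,B)|\le4\|A\|_{\max}\|B\|_{\max}$, we may discard it. The scalar term is negligible, because $\mathcal C(1,B)=-\vartheta\langle B\rangle/N$. What remains of $R$ is $R_0R/N$ times a scalar of size $O(N^{2\gamma}/\Psi)$.

By (24), the remaining contributions to the two forms are $\prec N^{4\gamma}\Psi^{5/2}$ and $\prec N^{2\gamma}\Psi^{7/2}$. Both are within the stated bounds. ∎

**Proof of Proposition 7.** By (4), Lemma 8 and $G'(1)=\mathfrak a^{-2}$,
$$\hat s(y):=\zeta-\mathfrak aK\langle R\rangle=s(y)+O_\prec(\Psi),\qquad \hat s(y)\prec1.$$
So we may replace $s$ by $\hat s$ in $F$ and $F_j$.

Let $\Delta(y,y')=\frac{s(y)-s(y')}{y-y'}$. The trace of (2) gives
$$(1-ww')\langle RR'\rangle=1+\mathfrak a\frac{\langle R\rangle-\langle R'\rangle}{w-w'}+O_\prec(\Psi).$$
Therefore
$$\langle RR'\rangle=K\Delta(y,y')+O_\prec(1).\tag{25}$$
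Next write (2) with both parameters equal to $w'$, multiply by $R$, and take the trace. This gives $(1-w'^2)\langle RR'^2\rangle=\mathfrak a\,\partial_{w'}\langle RR'\rangle+O_\prec(K)$. Therefore
$$\langle RR'^2\rangle=-\mathfrak aK^3\,\partial_{y'}\Delta(y,y')+O_\prec(K^2).\tag{26}$$

Let $R_j$ now denote the matrix at $y_j$. Use (7), (9) and $\|RDR\|_{\max}\prec1$ to get
$$\nabla_lR_{ll}=(R_{ll})^2-\tfrac1N(R^2)_{ll}+O_\prec(\Psi^3),$$
$$\nabla_lF=-\frac{\mathfrak aK}N\sum_jF_j\big((R_j^2)_{ll}-\langle R_j^2\rangle\big)+O_\prec(\Psi^2).$$
By (8), $\mathbb E[\langle DR\rangle F]=N^{-1}\sum_l\mathbb E\nabla_l(R_{ll}F)$. The cross term in the product rule is $\prec\Psi^3$. So Lemma 9 gives
$$\mathbb E[\langle DR\rangle F]=\mathbb E\Big[\Big(\langle R\rangle^2+\frac{\vartheta-1}N\langle R^2\rangle\Big)F-\frac{\vartheta\mathfrak aK}{N^2}\sum_jF_j\langle RR_j^2\rangle\Big]+O(N^{-1/61}\Psi^2).$$

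Multiply by $\mathfrak a^2K^2$, and recall that $\mathfrak a^2K^3=N$. By (1),
$$\mathfrak a^2K^2\langle DR\rangle=2\zeta(\zeta-s)+O_\prec(\Psi).$$
By (25) and (26), the right side becomes, within the stated error,
$$\mathbb E\Big[\big((\zeta-s)^2+(\vartheta-1)s'\big)F+\vartheta\sum_jF_j\,\partial_{y_j}\Delta(y,y_j)\Big].$$
Finally, $(\zeta-s)^2-2\zeta(\zeta-s)=s^2-y$. ∎

## 6. Proof of Theorem 2

By Proposition 7 and Theorem B, $\sum_i\delta_{x_i}$ converges vaguely in law to $\mathrm{Airy}_{2/\vartheta}$. It remains to show that the largest unforced point $x_+$ does not escape to $+\infty$.

By Theorem 1 and a diagonal argument, we can choose $\ell=N^{o(1)}$ so that $\mathbb P(x_+>\ell/2)\to0$. Let $y=x+i$ with $1\le x\le\ell/2$. Put $Z=s(y)^2-y$ and $J=\operatorname{Im}s(y)$.

We have $Z=(s-\zeta)(s+\zeta)$, $|\zeta|\ge\sqrt x$ and $\operatorname{Im}\zeta\le x^{-1/2}$. Hence
$$J\le x^{-1/2}+\min\big(|Z|^{1/2},\,x^{-1/2}|Z|\big),\qquad|s|\le|\zeta|+|Z|^{1/2}.\tag{27}$$
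In particular $J|s|\le C(1+|Z|)$. Since $\operatorname{Im}y=1$, we also have $|s'(y)|\le J$, and $|\partial_{y'}\Delta(y,y')|\le J$ for $y'\in\{y,\bar y\}$.

The variable $Z\bar Z^2$ is a polynomial in $s(y)$ and $s(\bar y)$ with coefficients $N^{o(1)}$. Applying Proposition 7 to its monomials gives
$$\mathbb E|Z|^4\le C\,\mathbb E\big[J|Z|^3+J|s||Z|^2\big]+o(1)\le C\big(1+\mathbb E|Z|^{7/2}\big).$$
So $\mathbb E|Z|^4\le C$, and (27) gives $\mathbb EJ^4\le Cx^{-2}$.

A point $x_i\in[x,x+1]$ forces $J\ge1/2$. This event therefore has probability at most $Cx^{-2}$. Summing over integers $x\ge x_0$,
$$\limsup_{N\to\infty}\mathbb P(x_+\ge x_0)\le C/x_0.$$
Together with vague convergence, this gives joint convergence of any fixed number of the largest unforced points to the top points of $\mathrm{Airy}_{2/\vartheta}$. The first of these has law $\mathrm{TW}_{2/\vartheta}$. ∎
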